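\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\MA}{\mathcal{A}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Amin}{\mathcal{A}_{\min}}
\newcommand{\CZ}{\operatorname{CZ}}

\newtheorem{mainthm}{\sc Theorem}
\newtheorem{maincor}{\sc Corollary}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{defn}[thm]{\sc Definition}

\title{On short closed characteristics on a convex three-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A closed characteristic on the boundary of a uniformly convex domain in $\R^4$ is shown to bound a disk-like global surface of section whenever its action is less than $3/2$ times the minimal action, or its Conley--Zehnder index is at most $4$. The index bound is optimal. The factor $3/2$ cannot be replaced by any number larger than $(5+\sqrt5)/4<2$, and for dynamically convex domains no factor larger than $1$ works.
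\end{abstract}

\section*{Introduction}

\paragraph{The main theorem.} Equip $\R^4$ with $\omega_0=dx_1\wedge dy_1+dx_2\wedge dy_2$. Let $X\subset\R^4$ be a \emph{uniformly convex} domain, that is, a compact convex domain whose boundary is smooth and has positive definite second fundamental form. The \emph{action} $\MA(\gamma)$ of a closed characteristic $\gamma$ on $\partial X$ is the symplectic area it encloses. The least action is denoted by $\Amin(X)$, and the closed characteristics attaining it are called \emph{systoles}. A \emph{disk-like global surface of section} is an embedded disk in $\partial X$, bounded by a closed characteristic, whose interior is transverse to the characteristic flow and is hit by all other trajectories in the future and in the past.

Answering a question of Hofer, Wysocki and Zehnder \cite{hwz}, Abbondandolo, Edtmair and Kang \cite{aek} proved that every systole bounds such a disk. Our main result is that this persists throughout a window of actions of universal relative size.

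\begin{mainthm}\label{main}
Let $X\subset\R^4$ be a uniformly convex domain. Every closed characteristic $\gamma$ on $\partial X$ with
\[
\MA(\gamma)<\tfrac32\,\Amin(X)
\]
bounds a disk-like global surface of section.
\end{mainthm}

No nondegeneracy is assumed, and $\gamma$ may have any index. Systoles have Conley--Zehnder index $3$ by \cite{eke}, so the next result is a second extension of the theorem of \cite{aek}. The index $\CZ$ refers to a global trivialization of the contact structure and is extended to degenerate orbits by lower semicontinuity.

\begin{mainthm}\label{index}
Let $X\subset\R^4$ be a uniformly convex domain. Every simple closed characteristic $\gamma$ on $\partial X$ with $\CZ(\gamma)\le4$ bounds a disk-like global surface of section.
\end{mainthm}

\paragraph{Consequences concerning symplectic embeddings.} Write $Z(a)=\{\pi(x_1^2+y_1^2)\le a\}$. Combining the two theorems with a result of Edtmair \cite{edt} gives the following.

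\begin{maincor}\label{cor}
Let $\gamma$ be as in Theorem \ref{main} or Theorem \ref{index}. Then some symplectomorphism $\phi$ of $\R^4$ maps $X$ into $Z(\MA(\gamma))$ in such a way that $\phi(X)\cap\partial Z(\MA(\gamma))=\phi(\gamma)$.
\end{maincor}

\paragraph{Optimality.} Knotted orbits are easily produced near the double cover of a systole. This suggests that Theorem \ref{main} might hold with the factor $2$. It does not.

\begin{mainthm}\label{sharp}
\begin{enumerate}
\item[(i)] For every $c>(5+\sqrt5)/4\approx1.809$, some uniformly convex domain $X\subset\R^4$ has a closed characteristic which is a trefoil knot and has action less than $c\,\Amin(X)$.
\item[(ii)] Some uniformly convex domain in $\R^4$ has a closed characteristic which is a trefoil knot and has Conley--Zehnder index $5$.
\end{enumerate}
\end{mainthm}

Thus Theorem \ref{index} is optimal, and the best factor in Theorem \ref{main} lies in $[3/2,(5+\sqrt5)/4]$. We have not determined its value. The example in (i) is a smoothing of the product of pentagons with which Haim-Kislev and Ostrover \cite{ho} disproved Viterbo's conjecture.

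\paragraph{Discussion of previous results.} By Hryniewicz \cite{hry}, a simple closed characteristic on $\partial X$ bounds a disk-like global surface of section if and only if it is unknotted and has self-linking number $-1$. These two properties were established for orbits of index $3$ under a curvature pinching condition by Hainz \cite{hai} (see also \cite{hh}), and for systoles in \cite{aek}, by means of Clarke duality, Floer homology and pseudoholomorphic planes. Hryniewicz and Salom\~ao \cite{hs} recently showed that the first property implies the second. We use their theorem in the last step. Our contribution is the proof that $\gamma$ is unknotted, which involves no pseudoholomorphic curves.

Like \cite{aek}, we rely on Clarke's dual principle \cite{cla}. Testing it on loops with reweighted and reordered velocities is an idea from Haim-Kislev's work on polytopes \cite{hk}. The use of special secants to detect knotting goes back to Pannwitz \cite{pan}; see also \cite{kup,bcss,den}.

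\paragraph{The uniform convexity assumption.} The existence theorem of \cite{hwz} and the results quoted from \cite{hry,hs} need only \emph{dynamical convexity}, the condition that all closed characteristics have index at least $3$. The action gap in Theorem \ref{main} is different in this respect.

\begin{mainthm}\label{dyn}
For every $c>1$, some dynamically convex starshaped domain $X\subset\R^4$ has a closed characteristic which is a trefoil knot and has action less than $c\,\Amin(X)$.
\end{mainthm}

\paragraph{Sketch of the proof of Theorem \ref{main}.} Suppose that the chords of two disjoint arcs of $\gamma$ cross. We call this a bow tie. Out of rescaled pieces of $\gamma$ one can then build two loops, and Clarke's principle bounds $\Amin(X)$ in terms of them. If $\MA(\gamma)<\frac32\Amin(X)$, it follows that the two chords together cut off more than half of the area of $\gamma$, whereas the chords of the two remaining arcs cut off less than half.

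Next, take a chord which bisects the area of $\gamma$, and project $\partial X$ to the two-sphere of half-planes bounded by the line of this chord. In the resulting knot diagram, every crossing which could obstruct unknotting is a bow tie. The two inequalities show that all crossings are compatible with a height function having a single maximum on $\gamma$. Hence $\gamma$ is unknotted.

\paragraph{Structure of the paper.} Section \ref{s:areas} introduces the test loops, and Section \ref{s:knots} finds the bow ties which a knotted orbit must have. These are excluded for short orbits in Section \ref{s:short} and for orbits of low index in Section \ref{s:index}. Theorems \ref{sharp} and \ref{dyn} are proved in Section \ref{s:examples}. Section \ref{s:proofs} contains the proofs of Theorems \ref{main} and \ref{index} and of Corollary \ref{cor}.

\numberwithin{equation}{section}

\section{Areas and test loops}\label{s:areas}

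Let $J_0$ be the complex structure with $\omega_0(u,v)=\langle J_0u,v\rangle$. In Sections \ref{s:areas}--\ref{s:index}, $X$ is uniformly convex with $0$ in its interior, and $H_X$ is the positively $2$-homogeneous function equal to $1$ on $\partial X$. We fix a simple closed characteristic $\gamma:\R/T\Z\to\partial X$, parametrized by $\gamma'=J_0\nabla H_X(\gamma)$. Then $\omega_0(\gamma,\gamma')=2$ and $T=\MA(\gamma)$. Since $-J_0\gamma'$ is an outer normal, uniform convexity gives $\omega_0(\gamma',\gamma'')>0$ and
\begin{equation}\label{convex}
\omega_0\big(\gamma'(t),x-\gamma(t)\big)>0\qquad\text{for all }x\in X\setminus\{\gamma(t)\}.
\end{equation}

\subsection{Cones and caps}

Let $[x,y,z]=\frac12\omega_0(y-x,z-x)$ be the symplectic area of a triangle. The \emph{chord} of an arc $I=[s,t]$, $s<t\le s+T$, is the segment from $\gamma(s)$ to $\gamma(t)$, and we put $e_I=\gamma(t)-\gamma(s)$. The areas of the cone over $I$ with vertex $x$ and of the cap cut off by the chord are
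\[
c_x(I)=\tfrac12\int_I\omega_0(\gamma-x,\gamma')\,dt,\qquad a(I)=a(s,t)=c_{\gamma(s)}(I).
\]
They are related by
\begin{equation}\label{cone}
c_x(I)=a(I)+[x,\gamma(s),\gamma(t)].
\end{equation}
In particular $a(I)=c_x(I)$ for all $x$ on the chord. The function $c_x$ is additive with total mass $T$, and it is positive for $x\in X$ by \eqref{convex}. Taking for $x$ an endpoint of the chord, we see that $a$ is positive and increasing under inclusion of arcs, and that the caps of complementary arcs add up to $T$.

\subsection{Clarke's inequality}

Let $h_X$ be the support function of $X$. Clarke's dual principle \cite{cla,eke} says that every closed Lipschitz curve $z$, with symplectic area $\MA(z)$, satisfies
\begin{equation}\label{clarke}
\Amin(X)\,\MA(z)\le\Big(\tfrac12\int h_X(-J_0z')\,dt\Big)^2.
\end{equation}

\begin{lem}\label{test}
Let $I_1,\dots,I_k$ be arcs and let $b_1,\dots,b_k\ge0$ satisfy $\sum b_ie_{I_i}=0$. Let $\Delta$ be the symplectic area of the closed polygon with successive edges $b_ie_{I_i}$. Then, for every $x\in\R^4$,
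\[
\Amin(X)\Big(\Delta+\sum b_i^2a(I_i)\Big)\le\Big(\sum b_ic_x(I_i)\Big)^2.
\]
Any of the $I_i$ may also be an infinitesimal arc at a point $t$, with the conventions $e=\gamma'(t)$, $a=0$ and $c_x=\frac12\omega_0(\gamma(t)-x,\gamma'(t))$.
\end{lem}

\begin{proof}
Concatenate translates of the curves $b_i\gamma|_{I_i}$, using a straight segment for an infinitesimal arc. The resulting loop has area $\Delta+\sum b_i^2a(I_i)$. Since $h_X(-J_0\gamma')=\omega_0(\gamma,\gamma')$, the right-hand side of \eqref{clarke} is $(\sum b_ic_0(I_i))^2$. The sum $\sum b_ic_x(I_i)$ does not depend on $x$, because $\sum b_ie_{I_i}=0$.
\end{proof}

We set $\eta=T/\Amin(X)-1\ge0$.

\begin{lem}\label{triangle}
Let $t_1<t_2<t_3<t_1+T$ and suppose that $[\gamma(t_1),\gamma(t_2),\gamma(t_3)]=-N\le0$. Then each of the three arcs between these points has cap at least $N$, and $N\le\eta T/2$.
\end{lem}

\begin{proof}
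The first claim follows from \eqref{cone}, with $x$ the opposite vertex. The three caps add up to $T+N$. Lemma \ref{test}, applied to the three arcs in reverse order with weights $1$, gives $\Amin(X)(T+2N)\le T^2$.
\end{proof}

\section{Detecting knotted orbits}\label{s:knots}

\begin{defn}\rm
A \emph{bow tie} is a quadruple $t_1<t_2<t_3<t_4<t_1+T$ such that the chords of $[t_1,t_2]$ and $[t_3,t_4]$ intersect. These two arcs are its \emph{crossing arcs}, and $[t_2,t_3]$ and $[t_4,t_1+T]$ are its \emph{gaps}. A \emph{degenerate bow tie} is a triple $t_1<t_2<t_3<t_1+T$ such that
\begin{equation}\label{degenerate}
\alpha\, e_{[t_1,t_2]}+\gamma'(t_2)+\beta\, e_{[t_2,t_3]}=0\qquad\text{for some }\alpha,\beta>0.
\end{equation}
Its \emph{gap} is $[t_3,t_1+T]$.
\end{defn}

\begin{prop}\label{top}
Suppose that $\gamma$ is knotted in $\partial X$, and let $v<w<v+T$. Then at least one of the following holds.
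\begin{enumerate}
\item[(a)] One of the arcs $L=[v,w]$ and $L'=[w,v+T]$ is a gap of a possibly degenerate bow tie.
\item[(b)] There are $v<s'\le s<w<r'\le r<v+T$ such that $(s,w,r,v+T)$ and $(v,s',w,r')$ are bow ties.
\end{enumerate}
\end{prop}

\begin{proof}
We assume that (a) and (b) fail and show that $\gamma$ is unknotted.

\medskip\noindent{\sc Step 1: coordinates.} Put $V=\gamma(v)$ and $W=\gamma(w)$. Identify $S^2$ with the set of half-planes bounded by the line $VW$, and for $x\in\partial X\setminus\{V,W\}$ let $\Pi(x)$ be the half-plane containing $x$. The open chord $VW$ lies in the interior of $X$. So $\Pi$ is a submersion, and its fibers are strictly convex planar arcs from $V$ to $W$. Put
\[
f_V(x)=\omega_0(\gamma'(v),x-V),\qquad f_W(x)=\omega_0(\gamma'(w),x-W),\qquad \zeta=\frac{\sqrt{f_V}}{\sqrt{f_V}+\sqrt{f_W}}.
\]
For $0<c<1$, the level $\{\zeta=c\}$ is cut out by a hyperplane which crosses the open chord $VW$. It therefore meets each fiber of $\Pi$ once and transversally. Hence
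\[
(\Pi,\zeta):\partial X\setminus\{V,W\}\to S^2\times(0,1)
\]
is a diffeomorphism, and $\partial X$ is obtained from $S^2\times[0,1]$ by collapsing each boundary sphere to a point.

We abbreviate $\Pi(\gamma(t))$ and $\zeta(\gamma(t))$ by $\Pi(t)$ and $\zeta(t)$. The functions $f_V\circ\gamma$ and $f_W\circ\gamma$ have nondegenerate minima at $v$ and $w$, and neither $\gamma'(v)$ nor $\gamma'(w)$ is parallel to $W-V$. So $(\Pi,\zeta)$ extends smoothly to each of the closed arcs $L$ and $L'$. This gives two disjoint embedded arcs in $S^2\times[0,1]$, transverse to the boundary. At each boundary sphere their endpoints are antipodal.

\medskip\noindent{\sc Step 2: crossings.} If $x,y$ lie in the same fiber of $\Pi$ and $\zeta(x)<\zeta(y)$, then $V,x,y,W$ are consecutive vertices of a convex quadrilateral. Therefore
\begin{equation}\label{diagonals}
\text{the segments }Vy\text{ and }xW\text{ intersect.}
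\end{equation}
Let $s_1<s_2$ be interior points of $L$ with $\Pi(s_1)=\Pi(s_2)$. Then $\zeta(s_1)<\zeta(s_2)$, for otherwise $(v,s_1,s_2,w)$ would be a bow tie with gap $L'$.

If $\Pi'(s)=0$ at an interior point of $L$, then $\gamma'(s)$ is tangent to the fiber. It is thus a combination of $\gamma(s)-V$ and $W-\gamma(s)$ in which both coefficients have the sign of $\zeta'(s)\neq0$. This sign is positive, for otherwise $(v,s,w)$ would be a degenerate bow tie with gap $L'$. The same two statements hold on $L'$ with the inequalities for $\zeta$ reversed.

It remains to consider crossings of $L$ with $L'$. Let
\begin{align*}
C_1&=\{(s,r)\in L\times L'\mid\Pi(s)=\Pi(r),\ \zeta(s)<\zeta(r)\},\\
C_2&=\{(s,r)\in L\times L'\mid\Pi(s)=\Pi(r),\ \zeta(s)>\zeta(r)\}.
\end{align*}
These sets are compact, because the two arcs are disjoint. The set $C_1$ misses the sides $s=w$ and $r=v+T$ of the rectangle, and $C_2$ misses the other two sides. If $(s,r)\in C_1$ and $(s',r')\in C_2$ satisfied $s'\le s$ and $r'\le r$, both would be interior points, and \eqref{diagonals} would give (b).

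So, in the coordinatewise order, the points below some point of $C_1$ and the points above some point of $C_2$ form two disjoint compact sets. Smoothing a staircase between them, we find a decreasing diffeomorphism $g:L\to L'$ whose graph lies strictly above $C_1$ and strictly below $C_2$.

\medskip\noindent{\sc Step 3: the isotopy.} Choose an increasing diffeomorphism $h:L\to[0,1]$ and extend it to $L'$ by $h(g(s))=h(s)$. By Step 2, the functions $h$ and $\zeta$ put any two points with the same image under $\Pi$ in the same order. Their derivatives have the same sign wherever $\Pi'=0$, and also at the endpoints of the arcs. Hence
\[
\big(\Pi,(1-\tau)\zeta+\tau h\big),\qquad\tau\in[0,1],
\]
is a smooth isotopy of the pair of arcs. At $\tau=1$ both arcs are transverse to all the spheres $S^2\times\{c\}$. A level preserving diffeomorphism then makes them vertical. Extending the isotopy to $S^2\times[0,1]$ and collapsing the boundary spheres, we obtain a homeomorphism taking $\gamma$ to the suspension of two points of $S^2$. Thus $\gamma$ is unknotted.
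\end{proof}

\section{Bow ties on short orbits}\label{s:short}

\begin{prop}\label{short}
Assume that $T<\frac32\Amin(X)$. Then every bow tie, with crossing arcs $I,I'$ and gaps $G,G'$, satisfies
\[
a(G)+a(G')<\frac T2<a(I)+a(I').
\]
The gap $G$ of every degenerate bow tie satisfies $a(G)<T/2$.
\end{prop}

\begin{proof}
After rescaling we have $T=1$. Then $\Amin(X)>2/3$ and $\eta<1/2$.

\medskip\noindent{\sc Step 1: two loops.} Write $I=[t_1,t_2]$, $G'=[t_2,t_3]$, $I'=[t_3,t_4]$, $G=[t_4,t_1+1]$, and put $S=-\frac12\omega_0(e_I,e_{I'})$. Exchanging $(I,G')$ with $(I',G)$ changes the sign of $S$, so we may assume $S\ge0$. Let $P$ be the intersection point of the two chords. Define $\alpha,\beta\in(0,1)$ by
\[
\gamma(t_2)-P=\alpha e_I,\qquad P-\gamma(t_3)=\beta e_{I'},
\]
and set $\bar\alpha=1-\alpha$, $\bar\beta=1-\beta$, $D=\bar\alpha\bar\beta S$. Then
\[
[P,\gamma(t_2),\gamma(t_3)]=\alpha\beta S,\qquad[P,\gamma(t_4),\gamma(t_1)]=-D.
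\]
The values of $c_P$ on $I,G',I',G$ are therefore
\begin{equation}\label{masses}
p=a(I),\qquad m'=a(G')+\alpha\beta S,\qquad q=a(I'),\qquad m=a(G)-D.
\end{equation}
They are positive and add up to $1$. Moreover $[\gamma(t_4),\gamma(t_1),\gamma(t_2)]=-\bar\beta S$ and $[\gamma(t_3),\gamma(t_4),\gamma(t_1)]=-\bar\alpha S$. By Lemma \ref{triangle},
\begin{equation}\label{lower}
p\ge\bar\beta S,\qquad q\ge\bar\alpha S,\qquad\max(\bar\alpha,\bar\beta)\,S\le\eta/2<1/4.
\end{equation}

Let $b$ be the random variable which takes the values $\alpha,1,\beta,0$ with probabilities $p,m',q,m$. Let $\mu\in(0,1)$ be its mean and $\sigma^2$ its variance. We apply Lemma \ref{test} twice, with $x=P$. The arcs $I,G',I'$ with weights $\alpha,1,\beta$ have $\Delta=\alpha\beta S$, and they give
\begin{equation}\label{loop}
\Amin(X)\,\mathbb E[b^2]\le\mu^2.
\end{equation}
The arcs $I,G,I'$, in this order and with weights $\bar\alpha,1,\bar\beta$, have $\Delta=D$, and they give
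\[
\Amin(X)\big(\mathbb E[(1-b)^2]+2D\big)\le(1-\mu)^2.
\]
These two inequalities can be rewritten as
\begin{equation}\label{two}
\eta\mu^2\ge\sigma^2,\qquad\eta(1-\mu)^2\ge\sigma^2+2D,\qquad\text{where}\quad\sigma^2\ge m'(1-\mu)^2+m\mu^2.
\end{equation}
Using the first if $\mu\le1/2$ and the second if $\mu\geq1/2$, we obtain $\eta\ge m+m'$. Hence $p+q\ge1-\eta>1/2$, which is the claimed inequality for the crossing arcs.

\medskip\noindent{\sc Step 2: the gap $G$.} By \eqref{loop},
\begin{equation}\label{min}
1-\Amin(X)\ge\min_{\lambda\in\R}\mathbb E[(1-\lambda b)^2].
\end{equation}
In particular $m<1/3$. Put $g=\sqrt{\bar\alpha\bar\beta}$ and $k=1-g^2$. By \eqref{masses} and \eqref{lower},
\begin{align*}
\mathbb E[(1-\lambda b)^2]&\ge m+S\big(\bar\beta(1-\lambda\alpha)^2+\bar\alpha(1-\lambda\beta)^2+\alpha\beta(1-\lambda)^2\big)\\
&=m+S\big(1+g^2-2k\lambda+(k^2-\alpha\beta g^2)\lambda^2\big).
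\end{align*}
We have $\alpha\beta=1-\bar\alpha-\bar\beta+g^2\le(1-g)^2$, and hence $k^2-\alpha\beta g^2\ge\alpha\beta(1+2g)$. The minimum over $\lambda$ of the last bracket is thus
\[
g^2-\frac{\alpha\beta g^2}{k^2-\alpha\beta g^2}\ \ge\ g^2-\frac{g^2}{1+2g}\ \ge\ g^2-\frac g3.
\]
Since $m+g^2S=a(G)$, and $gS<1/4$ by \eqref{lower}, inequality \eqref{min} yields
\begin{equation}\label{onegap}
a(G)\le1-\Amin(X)+\frac{gS}3<\frac5{12}.
\end{equation}

\medskip\noindent{\sc Step 3: both gaps.} If $m'<1/12$, then $a(G')<1/12$, and we conclude by \eqref{onegap}. Otherwise $m<1/3\le4m'$. Put $d=\eta-m-m'\ge0$. From \eqref{two} we get
\[
d\mu^2\ge m'(1-2\mu),\qquad d(1-\mu)^2\ge2D-m(1-2\mu).
\]
We claim that $m(1-2\mu)\le d$. This is clear for $\mu\ge1/2$, and for $\mu<1/2$ we have
\[
m(1-2\mu)\le4m'(1-2\mu)\le4d\mu^2\le d.
\]
The second inequality now gives $D\le d$. Therefore
\[
a(G)+a(G')\le m+m'+D\le\eta<1/2.
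\]

\medskip\noindent{\sc Step 4: degenerate bow ties.} Assume \eqref{degenerate}. Let $I=[t_1,t_2]$, $I'=[t_2,t_3]$, $p=a(I)$, $q=a(I')$ and $S=-\frac12\omega_0(e_I,e_{I'})$. By \eqref{convex}, $2\alpha S=\omega_0(\gamma'(t_2),e_{I'})>0$. The triangle $\gamma(t_1),\gamma(t_2),\gamma(t_3)$ has area $-S$. Hence $p+q+a(G)-S=1$, and Lemma \ref{triangle} gives $p,q\ge S$ and $S<1/4$.

Apply Lemma \ref{test} to the three terms of \eqref{degenerate}, with $x=\gamma(t_2)$. Here $\Delta=\alpha\beta S$, so
\begin{align*}
\Amin(X)&\le\frac{(\alpha p+\beta q)^2}{\alpha^2p+\beta^2q+\alpha\beta S}\\
&=p+q-\min_{\lambda\in\R}\big(p(1-\lambda\alpha)^2+q(1-\lambda\beta)^2+\lambda^2\alpha\beta S\big)\le p+q-\tfrac23S.
\end{align*}
In the last step we used that $(1-y)^2+(1-y')^2+yy'\ge2/3$ for all real $y,y'$. Thus $a(G)\le1-\Amin(X)+S/3<5/12$.
\end{proof}

\section{Bow ties on orbits of low index}\label{s:index}

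\subsection{The area form}

Let $\MM$ be the space of finite signed measures $b$ on $\R/T\Z$ with $\int\gamma'\,db=0$. We regard functions as densities. For $b\in\MM$ put $z_b(t)=\int_{[0,t]}\gamma'\,db$. After its jumps are filled with segments, $z_b$ is a closed curve. Its area is $Q(b)=B(b,b)$, where
\[
B(b,b')=\tfrac12\int\omega_0(z_{b'},\gamma')\,db
\]
is a symmetric bilinear form. The integrand is continuous and periodic, because each jump of $z_{b'}$ is parallel to $\gamma'$. The number $B(b,1)$ is the total mass of $b$. Let $\MM_0\subset\MM$ be the subspace of measures of total mass zero, and let $\bar b\in\MM_0$ be obtained from $b$ by subtracting a constant.

\begin{lem}\label{morse}
A subspace of $\MM_0$ on which $Q$ is positive definite has dimension at most $\CZ(\gamma)-3$.
\end{lem}

\begin{proof}
Let $A(t)=\nabla^2H_X(\gamma(t))$, and let $\Phi$ be the linearized flow of $H_X$ along $\gamma$. The Morse index of the dual form
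\[
\mathcal I(\xi)=\tfrac12\int_0^T\langle A^{-1}J_0\xi',J_0\xi'\rangle\,dt-\MA(\xi),\qquad\xi\in H^1(\R/T\Z,\R^4)/\R^4,
\]
equals $\CZ(\Phi)-2$; see \cite[Section 15.1]{lon} and \cite{ak}. The path $\Phi$ is the direct sum of the transverse linearized flow and of the identity on the plane spanned by $\gamma$ and $\gamma'$. The second summand has index $-1$. So $\mathcal I$ has Morse index $\CZ(\gamma)-3$.

For $b\in\MM_0$ put $\theta(t)=b([0,t])$ and $\xi=z_b-\theta\gamma'$. Then $\xi$ is a Lipschitz loop depending linearly on $b$, with $\xi'=-\theta\gamma''$. Using $\gamma''=J_0A\gamma'$ and integrating by parts, we find
\[
\MA(\xi)=Q(b)+\tfrac12\int\theta^2\langle A\gamma',\gamma'\rangle\,dt,\qquad\langle A^{-1}J_0\xi',J_0\xi'\rangle=\theta^2\langle A\gamma',\gamma'\rangle.
\]
Hence $\mathcal I(\xi)=-Q(b)$.
\end{proof}

Call a measure \emph{unimodal} if, for some points $t_+\ne t_-$, it is the sum of a nonnegative atom at $t_+$, a nonpositive atom at $t_-$, and a density which is nondecreasing from $t_-$ to $t_+$ and nonincreasing from $t_+$ to $t_-$. Adding a constant preserves this property. A step function whose jumps change sign exactly twice around the circle is unimodal.

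\begin{lem}\label{unimodal}
If $b\in\MM$ is unimodal and nonzero, then $Q(b)>0$.
\end{lem}

\begin{proof}
Write $b=b_+-b_-$. The two parts live on complementary arcs, one of which may be a point. Cutting $z_b$ along a segment gives $Q(b)=\widetilde Q(b_+)+\widetilde Q(b_-)$, where
\[
\widetilde Q(\nu)=\tfrac12\iint_{s<t}\omega_0(\gamma'(s),\gamma'(t))\,d\nu(s)\,d\nu(t)
\]
for a measure $\nu$ on an arc. Each $b_\pm$ is a positive superposition of the indicator functions of nested arcs containing $t_\pm$ and of the atom $\delta_{t_\pm}$. Let $I$ be one of these arcs, let $x$ be the midpoint of its chord, and let $I'\subset I$. The polarization $\widetilde B$ of $\widetilde Q$ satisfies
\[
\widetilde B(1_I,1_{I'})=c_x(I')>0,\qquad\widetilde B(1_I,\delta_{t_\pm})=\tfrac12\omega_0\big(\gamma(t_\pm)-x,\gamma'(t_\pm)\big)\geq0,\qquad\widetilde Q(\delta_{t_\pm})=0.
\]
So $Q(b)>0$ unless the density of $b$ vanishes. In that case $\gamma'(t_+)$ would be a positive multiple of $\gamma'(t_-)$. This is impossible, since the Gauss map of $\partial X$ is injective.
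\end{proof}

\subsection{Excluding the two alternatives}

\begin{prop}\label{low}
If $\CZ(\gamma)\le4$, then $\gamma$ is unknotted.
\end{prop}

\begin{proof}
By Lemma \ref{morse}, $Q$ is not positive definite on any plane in $\MM_0$. Suppose that $\gamma$ is knotted.

\medskip\noindent{\sc Step 1.} Alternative (b) of Proposition \ref{top} never holds. Indeed, the weights $\alpha,1,\beta,0$ of Section \ref{s:short} associate a step function in $\MM$ with each bow tie. The two bow ties in (b) give a function $b_1$ which jumps up at $r,v$ and down at $s,w$, and a function $b_2$ which jumps up at $v,s'$ and down at $w,r'$. Their jumps at $v$ and $s'$ show that they are linearly independent modulo constants.

In the cyclic order $v,s',s,w,r',r$, the jumps of $y_1b_1+y_2b_2$ have the weak signs
\[
(+,+,-,-,-,+)\quad\text{if }y_1,y_2\ge0,\qquad(*,-,-,*,+,+)\quad\text{if }y_1\ge0\ge y_2,
\]
where $*$ is arbitrary. Hence all linear combinations of $b_1$ and $b_2$ are unimodal. By Lemma \ref{unimodal}, $Q$ is positive definite on the plane spanned by $\bar b_1$ and $\bar b_2$, a contradiction.

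\medskip\noindent{\sc Step 2.} A \emph{bump} on a closed arc of length less than $T$ is a probability measure in $\MM$ which is supported on that arc, and which consists of a density that is nondecreasing up to some point and nonincreasing afterwards, together with a possible atom at that point.

This point is never an endpoint $t$ of the arc: otherwise $\omega_0(\int\gamma'\,db,\gamma'(t))=0$ would force the density to vanish, by \eqref{convex}, and a single atom does not belong to $\MM$. Sufficiently short arcs carry no bumps. A weak limit of bumps on converging arcs is a bump on the limit arc, as long as its length is less than $T$.

The complement of a gap of a bow tie carries a bump, given by the normalized weights $\alpha,1,\beta$. In the degenerate case the middle weight is an atom. By Step 1 and Proposition \ref{top}, for all $v\ne w$ at least one of the two complementary arcs $[v,w]$ and $[w,v]$ carries a bump.

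Let $Y\subset(\R/T\Z)^2$ be the set of pairs $(v,w)$, $v\neq w$, for which both arcs do. It is compact and invariant under $(v,w)\mapsto(w,v)$. For fixed $v$, the values of $w$ for which $[v,w]$ carries a bump form a nonempty closed final segment of $(v,v+T)$. Those for which $[w,v]$ carries one form a nonempty closed initial segment. The two segments cover $(v,v+T)$, so they meet in an interval. Thus $Y$ projects onto the circle with connected fibers, and $Y$ is connected.

\medskip\noindent{\sc Step 3.} Fix a bump $b_0$. By Lemma \ref{unimodal}, $Q(\bar b_0)>0$. The weakly continuous functional $F(b)=B(b,\bar b_0)=B(\bar b,\bar b_0)$ does not vanish at any nonconstant unimodal $b\in\MM$, for otherwise $\bar b$ and $\bar b_0$ would span a positive plane.

Let $(v,w)\in Y$, and let $b$ and $b'$ be bumps on $[v,w]$ and $[w,v]$. All the measures $(1-\tau)b-\tau b'$, $\tau\in[0,1]$, are unimodal and nonconstant. Hence $F(b)$ and $F(b')$ have opposite signs. It follows that the sign of $F(b)$ depends only on $(v,w)$, and that it changes when $v$ and $w$ are exchanged. By weak compactness of bumps, this sign is a continuous function on $Y$. This contradicts the connectedness of $Y$.
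\end{proof}

\section{Knotted orbits of small action or index}\label{s:examples}

\subsection{Prescribing a closed characteristic}

The next lemma is a variant of Ghomi's extension theorem for strictly convex submanifolds \cite{gho}.

\begin{lem}\label{extend}
Let $\gamma$ be a smooth closed curve in $\R^4$ with $\omega_0(\gamma',\gamma'')>0$, and let $C\subset\R^4$ be compact. Assume that $\omega_0(\gamma'(t),x-\gamma(t))>0$ whenever $x\in C$, or $x=\gamma(s)$ with $s\ne t$. Then $\gamma$ is a closed characteristic on the boundary of a uniformly convex domain containing $C$.
\end{lem}

\begin{proof}
Put
\[
\varphi_t(x)=|x-\gamma(t)|^2-2R\,\omega_0(\gamma'(t),x-\gamma(t)),\qquad\varphi=\max_t\varphi_t.
\]
For $R$ large, $\varphi<0$ on $C$, and for each $s$ the function $t\mapsto\varphi_t(\gamma(s))$ attains its maximum $0$ only at $t=s$, nondegenerately. So $\varphi$ is smooth near $\gamma$, and along $\gamma$ we have $\varphi=0$ and $J_0\nabla\varphi=2R\gamma'$. Moreover, $\varphi-|x|^2$ is convex.

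Let $\chi$ be a cutoff function which equals $1$ near $\gamma$ and is supported where $\varphi$ is smooth, and let $\varphi^\delta$ be a mollification of $\varphi$. For small $\delta$, the smooth function $\chi\varphi+(1-\chi)\varphi^\delta$ has uniformly positive Hessian and is negative on $C$. Its sublevel set at $0$ is the required domain.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}

\begin{proof}[Proof of (i)]
Identify the $x$-plane and the $y$-plane with $\C$, and let $\varrho=e^{2\pi i/5}$ and $\kappa=2\sin(2\pi/5)$. Let
\[
K=\{y\mid\langle y,\varrho^j\rangle\le1\text{ for all }j\},\qquad P=\{(x,y)\mid x\in iK,\ y\in K\}.
\]
Haim-Kislev and Ostrover \cite{ho} proved that the Lagrangian product of a regular pentagon of circumradius $1$ with its rotation by a right angle has minimal action $2\cos\frac\pi{10}\,(1+\cos\frac\pi5)$. Here $\Amin$ is extended to convex bodies by continuity; it is $2$-homogeneous and monotone under inclusion. Since $K$ has inradius $1$,
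\[
\Amin(P)=\frac{2\cos\frac\pi{10}\,(1+\cos\frac\pi5)}{\cos^2\frac\pi5}.
\]

Put $u_j=i\varrho^{2j+1}$ and $w_j=\varrho^{2j}$, so that $w_{j+1}-w_j=\kappa u_j$ and $u_j-u_{j-1}=-\kappa w_j$. Consider the decagon $\Gamma$ with vertices
\[
z_{2j}=(u_j,w_j),\qquad z_{2j+1}=(u_j,w_{j+1}),\qquad j\in\Z/5\Z.
\]
Its symplectic area is $5\kappa$, and
\begin{equation}\label{ratio}
\frac{5\kappa}{\Amin(P)}=\frac{5\cos^2\frac\pi5}{1+\cos\frac\pi5}=\frac{5+\sqrt5}4.
\end{equation}
Let $e_k=z_{k+1}-z_k$ and $f_k(z)=\omega_0(e_k,z-z_k)$. Then $f_{2j}=\kappa(1-\langle x,u_j\rangle)$ and $f_{2j+1}=\kappa(1-\langle y,w_{j+1}\rangle)$. Thus $P=\bigcap_k\{f_k\ge0\}$, and $f_k$ is positive on $\Gamma$ away from the $k$-th edge. In particular $\omega_0(e_k,e_{k+1})>0$. We also have $\omega_0(e_k,e_{k+2})=0$.

In the coordinates $W_\pm=y\pm ix$, the vertex $z_k$ is given by
\[
W_+=(1-\varrho)(-\varrho)^k,\qquad W_-=(1+\varrho)\varrho^k.
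\]
So $W_-$ runs twice around a convex pentagon, $W_+$ winds three times clockwise around $0$, and the half-period shift acts by $(W_+,W_-)\mapsto(-W_+,W_-)$. Hence the radial projection of $\Gamma$ to $S^3$ is a closed two-strand braid with three half twists, that is, a trefoil.

We now round the corners, respecting this symmetry. Replace the two half-edges at $z_k$ by an arc $\Gamma_k$ of positive curvature in the plane they span, tangent to them at the midpoints of the edges and $\delta$-close to them. This gives a $C^1$ curve $\gamma$, which we parametrize by arc length. On $\Gamma_k$ we have $\gamma'=\alpha e_{k-1}+\beta e_k$, with $\alpha,\beta\ge0$ and $\alpha+\beta$ bounded away from $0$, and
\[
\omega_0\big(\gamma'(t),z-\gamma(t)\big)=\alpha f_{k-1}(z)+\beta f_k(z)+O(\delta).
\]
Fix $\varepsilon>0$. For small $\delta$, this expression is positive on $(1-\varepsilon)P$ and on all the arcs other than $\Gamma_{k-1},\Gamma_k,\Gamma_{k+1}$. On these three arcs it is positive for $z\neq\gamma(t)$ as well. Indeed, the relations between the $e_k$ show that there $\omega_0(\gamma'(t),\gamma'(r))$ has the weak sign of $r-t$, and the strict sign for $r$ near $t$.

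Finally, mollify $\gamma$ with a very narrow kernel. For $r$ near $t$, the function $\omega_0(\gamma'(t),\gamma''(r))$ has a positive lower bound, and this bound survives mollification. The remaining inequalities are $C^1$-open, and the description as a braid is unaffected. Lemma \ref{extend} yields a uniformly convex domain $X\supset(1-\varepsilon)P$ with a trefoil closed characteristic whose action is as close to $5\kappa$ as we wish. Since $\Amin(X)\ge(1-\varepsilon)^2\Amin(P)$, the claim follows from \eqref{ratio}.
\end{proof}

\begin{proof}[Proof of (ii)]
In the usual complex coordinates on $\R^4=\C^2$, consider the trefoil $\gamma_\varepsilon(t)=(\varepsilon e^{3it},e^{2it})$, $t\in\R/2\pi\Z$. For small $\varepsilon>0$, the construction in Lemma \ref{extend} works with $C=\{0\}$ and $R=2$, since
\[
\varphi_t(\gamma_\varepsilon(s))=-10\varepsilon^2\big(1-\cos3(s-t)\big)-6\big(1-\cos2(s-t)\big).
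\]
Along $\gamma_\varepsilon$ we have
\[
\nabla^2\varphi=2\,\mathrm{id}+\frac{n\otimes n}{|\partial_t^2\varphi_t|},\qquad n=\partial_t\nabla\varphi_t.
\]
This converges as $\varepsilon\to0$, and the limit of $n$ lies in the second complex line. So the transverse linearized flow of $\varphi/4$ converges to the rotation $e^{it/2}$ of the first complex line, along the doubly covered circle $\gamma_0$. In the global trivialization, the limit path has rotation number $2+\frac12$. It is nondegenerate and has index $5$. Hence $\CZ(\gamma_\varepsilon)=5$ for small $\varepsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{dyn}}

We modify a periodic Reeb flow inside a solid torus, in the spirit of \cite{abhs}. Recall that a periodic orbit has index at least $3$ if and only if its rotation number in the global trivialization exceeds $1$.

The standard contact form $\lambda$ on $\{\pi|z_1|^2/2+\pi|z_2|^2/3=1\}$ has volume $6$ and is dynamically convex. It has two exceptional orbits, of actions $2$ and $3$. All other orbits are trefoils of action $6$ and rotation number $5$. The orbit space has area $1$. So for each small $\delta>0$ there is an invariant solid torus, disjoint from the exceptional orbits, on which
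\[
\lambda=6\,d\theta+\rho\,d\phi,\qquad\theta,\phi\in\R/\Z,\quad0\le\rho\le1-\delta.
\]
Here $\rho=\pi r^2$ and $\phi$ are polar coordinates on a disk.

Choose a smooth function $f$ on $[0,1-\delta]$ with $f(0)=2+5\delta$, $0\le f'<4$, and $f=6$ near $1-\delta$. Then $f(\rho)>2+4\rho$, and hence $f-\rho f'>2$. Replace $\lambda$ on the solid torus by $\tilde\lambda=f(\rho)\,d\theta+\rho\,d\phi$. The linear interpolation between $\lambda$ and $\tilde\lambda$ consists of contact forms. By Gray's theorem, $\tilde\lambda$ is induced by a starshaped domain $X$.

On the solid torus, the Reeb vector field of $\tilde\lambda$ is $(\partial_\theta-f'\partial_\phi)/(f-\rho f')$. The frame of the contact structure obtained by projecting to the disk turns $5$ times, relative to the global one, during each revolution in $\theta$. A periodic orbit making $l$ revolutions in $\theta$ therefore has action $l(f-\rho f')>2$ and rotation number $l(5-f')>1$. The orbits outside the solid torus are unchanged. Thus $X$ is dynamically convex and $\Amin(X)=2$, while the core of the solid torus is a trefoil of action $2+5\delta$. \qed

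\section{Proofs of Theorems \ref{main} and \ref{index} and Corollary \ref{cor}}\label{s:proofs}

The boundary of a uniformly convex domain is dynamically convex \cite[Theorem 3.4]{hwz}. We use two facts about a simple periodic orbit $\gamma$ of a dynamically convex Reeb flow on $S^3$.
\begin{itemize}
\item Its self-linking number is $2g-1$, where $g$ is its Seifert genus \cite[Theorem 1.2]{hs}.
\item If it is unknotted and has self-linking number $-1$, then it bounds a disk-like global surface of section \cite[Theorem 1.7]{hry}.
\end{itemize}
It is therefore enough to prove that $\gamma$ is unknotted. For Theorem \ref{index}, this is Proposition \ref{low}.

\begin{proof}[Proof of Theorem \ref{main}]
The orbit $\gamma$ is simple, because its action $T$ is less than $2\Amin(X)$. Suppose that it is knotted. Fix $v$ and choose $w$ with $a(v,w)=T/2$. Then $a(w,v+T)=T/2$ as well. By Proposition \ref{short}, neither of these two arcs is a gap of a possibly degenerate bow tie. So alternative (b) of Proposition \ref{top} holds.

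The first bow tie in (b) has gaps $[v,s]$ and $[w,r]$. The second has crossing arcs $[v,s']\subset[v,s]$ and $[w,r']\subset[w,r]$. Proposition \ref{short} and the monotonicity of $a$ give
\[
\frac T2<a(v,s')+a(w,r')\le a(v,s)+a(w,r)<\frac T2,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
On the boundary of a uniformly convex domain, an orbit which bounds a disk-like global surface of section also bounds a $\partial$-strong one \cite{fh}. For every such orbit $\gamma$, \cite[Theorem 1.3]{edt} provides a symplectomorphism which maps $X$ into $Z(\MA(\gamma))$, the image touching the boundary of the cylinder exactly along the image of $\gamma$.
\end{proof}

\end{document}
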